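\documentclass[12pt,letterpaper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\E}{\mathbf E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bR}{\mathbf R}
\newcommand{\bt}{\mathbf t}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\sS}{\mathsf S}
\newcommand{\sC}{\mathsf C}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\tV}{\widetilde V}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\begin{document}

\title[The weakly disordered Anderson strip]{Localization length and eigenvectors of the weakly disordered Anderson strip}
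\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the localization length of the standard Anderson model on a wide strip at weak disorder. Let $W$ be the width and $\la\le W^{-C_0}$ the disorder strength, and let the energy avoid a set of vanishing measure. As $W\to\infty$, the $k$th smallest positive Lyapunov exponent is asymptotic to $k/\xi$, where
$$
\xi=\frac{W}{\la^2}\,\frac{\sum_a v_a}{\sum_a v_a^{-1}}
$$
and the $v_a$ are the speeds of the open channels. A piece of length $\la^{-2}\ll n\ll\xi$ has conductance $(1+o(1))\xi/n$. This is the relation between conduction and localization predicted by Thouless and Dorokhov.

\medskip

\noindent For a piece of length comparable to $\xi$, with a random boundary condition at one end, we show that the eigenvectors have the shape found by Rifkind and Vir\'ag for a single chain: the exponential of a Brownian motion with a drift toward a uniformly placed center.
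\end{abstract}

\maketitle

\section{Introduction}

The Anderson model on the strip $\Z\times\{1,\dots,W-1\}$ is the operator
\begin{equation}\label{model}
(H\psi)_x=\psi_{x+1}+\psi_{x-1}+(\Delta+\la V_x)\psi_x .
\end{equation}
Here $\psi_x\in\mathbb C^{W-1}$ is the $x$th slice of $\psi$, and $\Delta$ is the adjacency matrix of a path. The $V_x$ are diagonal matrices. Their entries are independent and have a fixed bounded law with mean $0$ and variance $1$. No density is assumed.

Without disorder the strip splits into channels. The eigenvectors of $\Delta$ are $\chi_a(y)=\sqrt{2/W}\sin(\pi ay/W)$, with eigenvalues $e_a=2\cos(\pi a/W)$. At energy $E$, channel $a$ is \emph{open} if $|E-e_a|<2$, and \emph{closed} otherwise. An open channel carries plane waves of speed $v_a=\sqrt{4-(E-e_a)^2}$.

With disorder, the transfer matrices
$$
\begin{pmatrix}E-\Delta-\la V_x&-I\\ I&0\end{pmatrix}
$$
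have Lyapunov exponents $\pm\gamma_k$, which we order as $0\le\gamma_1\le\dots\le\gamma_{W-1}$. The localization length is $1/\gamma_1$. A wave is scattered after about $\la^{-2}$ slices, but it localizes much later. Thouless \cite{Th} predicted that this happens at the length where the conductance given by Ohm's law drops to order one. The theory of Dorokhov \cite{Do} and Mello, Pereyra and Kumar \cite{MPK}, known as DMPK, makes this exact: if Ohm's law reads $g=\xi/n$ at length $n$, then $\gamma_k\sim k/\xi$. See \cite{Be} for a review. Physicists also predict that an eigenvector of a thick wire has the same envelope as that of a single weakly disordered chain \cite{Mi}. For the chain, Rifkind and Vir\'ag \cite{RV} identified the limiting envelope and conjectured that it is universal in one dimension.

The DMPK theory assumes that all channels are equivalent. This is false for \eqref{model}, where some channels are closed and the open ones have speeds reaching down to zero. We prove the three predictions for \eqref{model} itself.

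Let $\zeta_a$ solve $\zeta_a+\zeta_a^{-1}=E-e_a$, with $\im\zeta_a>0$ in open channels and $|\zeta_a|\le1$ in closed ones. Let $\cG_W$ be the set of $E\in(-4,4)$ such that
\begin{equation}\label{good}
\bigl||E-e_a|-2\bigr|\ge W^{-11/10}\ \text{ for all }a,\qquad
\Bigl|\prod_{a\text{ open}}\zeta_a^{j_a}-1\Bigr|\ge W^{-200}
\end{equation}
for all integer vectors $j$ with $0<\sum|j_a|\le4$. By Lemma \ref{l:energies}, the complement of $\cG_W$ in $(-4,4)$ has measure $O(W^{-1/10})$. All limits in this paper are taken in the regime
\begin{equation}\label{regime}
W\to\infty,\qquad 0<\la\le W^{-C_0},\qquad E\in\cG_W,\qquad E\to E_*,\quad 0<|E_*|<4,
\end{equation}
where $C_0$ is a large absolute constant. Put $v(q)=\sqrt{4-(E_*-2\cos q)^2}$ and
\begin{equation}\label{xi}
\theta^2=\frac{\int v(q)^{-1}\,dq}{\int v(q)\,dq},\qquad\qquad \xi=\frac{W}{\theta^2\la^2},
\end{equation}
where both integrals run over $\{q\in(0,\pi):|E_*-2\cos q|<2\}$.

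\begin{theorem}\label{t:lyap}
For every fixed $k\ge1$ we have $\xi\gamma_k\to k$.
\end{theorem}

Next keep the potential only on the slices $1,\dots,n$. The conductance $g$ is the squared Hilbert--Schmidt norm of the resulting transmission matrix between open channels.

\begin{theorem}\label{t:ohm}
If $\la^2n\to\infty$ and $n/\xi\to0$, then $gn/\xi\to1$ in probability.
\end{theorem}

For the eigenvectors, let $H_n$ be \eqref{model} on the slices $1,\dots,n$, with boundary conditions $\psi_0=0$ and $\psi_{n+1}=K\psi_n$. In the channel basis, the real symmetric matrix $K$ is $\diag(\zeta_a)$ on the closed channels. On the open channels it is
\begin{equation}\label{bc}
K=\diag(\re\zeta_a)+\tfrac i2\,v^{1/2}(1-\sC)(1+\sC)^{-1}v^{1/2},\qquad v=\diag(v_a),
\end{equation}
where $\sC$ is an independent matrix from the circular orthogonal ensemble (COE). This is the multichannel version of a uniformly random boundary phase. The \emph{shape} of a vector $\psi$ is the probability measure $\nu_\psi=\|\psi\|^{-2}\sum_x|\psi_x|^2\delta_{x/n}$ on $[0,1]$. The law of the shape of an eigenvector at energy $E$ is defined by
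\begin{equation}\label{palm}
\E^E F(\nu)=\lim_{\eta\to0}\frac{\E\sum_{|\mu-E|\le\eta}F(\nu_{\psi^\mu})}{\E\sum_{|\mu-E|\le\eta}1}.
\end{equation}
The sums run over the eigenpairs $(\mu,\psi^\mu)$ of $H_n$, and $F$ is bounded and weakly continuous.

\begin{theorem}\label{t:shape}
Suppose that $8n/\xi\to\tau\in(0,\infty)$. Let $U$ be uniform on $[0,1]$, and let $\mathcal Z$ be an independent two-sided Brownian motion. Then the shape of an eigenvector at energy $E$ converges in law to the probability measure on $[0,1]$ whose density at $y$ is proportional to
$$
\exp\Bigl(\frac{\mathcal Z_{\tau(y-U)}}{\sqrt2}-\frac{\tau|y-U|}4\Bigr).
$$
\end{theorem}

This is exactly the law in \cite{RV}. The number of channels and their speeds enter only through $\xi$.

The proofs separate two scales. On the scale $\xi$, the evolution depends on the channels only through one number: the mean inverse speed of the wave that has penetrated the wire. This number is decided in the last few mean free paths. There, as $W\to\infty$, the intensities follow a deterministic Riccati equation. It is the Ambartsumian--Chandrasekhar equation of radiative transfer \cite{Ch}. Monotonicity shows that its only relevant solution is stationary. A sum rule, which is a version of Hopf's boundary identity for the Milne problem \cite{Ho}, then shows that the number is $\theta$. We never need the invariant measure of the transfer matrices.

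\subsection*{Earlier work}
The closest result is due to Schulz-Baldes \cite{SB}. At fixed $W$ he expanded $\gamma_1$ to second order in $\la$, and deduced that the localization length is at most of order $W/\la^2$. His formula involves the unknown distribution of a Lyapunov vector over the channels. Theorem \ref{t:local} below determines the corresponding distribution for large $W$. Sadel and Schulz-Baldes \cite{SS} computed invariant measures at weak disorder in models with more symmetry.

Diffusion limits for the transfer matrix at fixed width were obtained in \cite{KVV} for the chain and in \cite{BD,VV} for strips. They were extended to closed channels in \cite{SV}. Theorem \ref{t:avg} is a quantitative statement of the same type. Bachmann, Butz and De Roeck \cite{BBD} proved Ohm's law for the ideal DMPK ensembles. They found that the real Anderson model deviates from the ideal ensemble at finite width, and asked whether the deviation disappears for thick wires. That it does was argued in the physics literature, for instance in \cite{MT}.

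The shape in \cite{RV} also appears for the white noise operator on the line \cite{DL}. For random band matrices, the order of the localization length follows from \cite{Dr,YY}, and the critical crossover in the Gaussian case is treated in \cite{GR}. See \cite{Yin} for the localization scale of the block Anderson model. To our knowledge, Theorems \ref{t:lyap}--\ref{t:shape} are new for \eqref{model} even when $\la\to0$ before $W\to\infty$.

Section \ref{s:transfer} sets up the transfer matrix evolution and averages out its fast phases. Section \ref{s:local} identifies the local limit of the channel profile. Section \ref{s:proofs} derives the three theorems from it. Section \ref{s:tight} contains the compactness argument, and the Appendix has two elementary lemmas.

\subsection*{Universality conjectures}
Our argument needs $W$ to be much smaller than the mean free path, and Theorem \ref{t:shape} uses the randomness of $K$. We expect more to be true.

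\begin{conjecture}
The three theorems hold, at most energies, whenever $1\ll W\ll\la^{-2}$. Theorem \ref{t:shape} also holds with Dirichlet conditions at both ends. When $n/\xi$ converges, the law of $g$ converges to the many-channel limit of the DMPK law.
\end{conjecture}

\section{Transfer Matrix}\label{s:transfer}

Constants $C,c$ may depend on $E_*$, on the law of the potential and on fixed parameters. Exponents in bounds of the form $W^C$ are absolute, and $C_0$ is chosen larger than all of them. We write $\eps$ for any quantity that is $O(\la W^C)$. The symbol $\|\cdot\|$ is the operator norm, and $|\cdot|$ is the Euclidean or Hilbert--Schmidt norm.

We work in the channel basis. Superscripts $o$ and $c$ denote open and closed blocks. Let $\zeta=\diag(\zeta_a)$, and extend $v$ to all channels by $v=(\zeta-\zeta^{-1})/i$. By \eqref{good}, $\|v^{-1}\|\le W^{11/20}$, and $|\zeta_a|\le1-1/W$ in closed channels.

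For a solution of $H\psi=E\psi$, define the amplitudes $\alpha_x,\beta_x$ by
\begin{equation}\label{amp}
\psi_x=v^{-1/2}(\alpha_x+\beta_x),\qquad \psi_{x+1}=v^{-1/2}(\zeta^{-1}\alpha_x+\zeta\beta_x).
\end{equation}
With $\tV_x=v^{-1/2}V_xv^{-1/2}$, the equation becomes
$$
\alpha_x+\beta_x=\zeta^{-1}\alpha_{x-1}+\zeta\beta_{x-1},\qquad
\alpha_x=\zeta^{-1}\alpha_{x-1}-i\la\tV_x(\alpha_x+\beta_x).
$$
We impose a left boundary condition $\beta_0=\bR_0\alpha_0$. The choice $\bR_0=-1$ is the Dirichlet condition, and $\bR_0=0$ describes a clean lead. Then $\beta_x=\bR_x\alpha_x$ for a symmetric reflection matrix $\bR_x$. A linear functional on the space of solutions can be written as $\psi\mapsto\bt_x^T\alpha_x$ for each $x$. With $\bR^-=\zeta\bR_{x-1}\zeta$ we get
\begin{equation}\label{rec}
1+\bR_x=J_x(1+\bR^-),\qquad \bt_x=J_x\zeta\bt_{x-1},\qquad
J_x=\bigl(1-i\la(1+\bR^-)\tV_x\bigr)^{-1},
\end{equation}
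and $\alpha_{x-1}=\zeta J_x^T\alpha_x$. We allow $\bt$ to have several columns. We write $R=\bR^{oo}$ and $t=\bt^o$.

\begin{lemma}\label{l:exact}
For large $W$ the following hold for every realization of the potential.
\begin{enumerate}
\item The recursion \eqref{rec} is well defined, $\|R_x\|\le1$, $\|\bR_x^{oc}\|=\eps$ and $\|\bR_x^{cc}\|\le\eps+(1-1/W)^x$.
\item For a large absolute $C_1$, the cone condition $|\bt^c|\le\la W^{C_1}|t|$ is preserved as $x$ increases. The same condition on $\alpha_x$ is preserved as $x$ decreases.
\item In the Dirichlet case $R$ is unitary. If the functionals are real on real solutions, then $R\bar t=t$.
\item In the case of a lead, if the functionals are the entries of $\alpha_0^o$, then $RR^*+tt^*=1$. The conductance is $g=|t_n|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
While $\|\bR\|\le2$ we have $J_x=1+\eps$. Since $\zeta$ contracts closed channels by $1-1/W$, this propagates the bounds on $\bR^{oc}$ and $\bR^{cc}$, and it gives (2).

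Consider a solution with $\alpha_x=(u,0)$. Its flux $2\im(\psi_x^*\psi_{x+1})$ equals $|Ru|^2-|u|^2$, and the flux does not depend on $x$. At $x=0$ it is $0$ in the Dirichlet case, and $-|\alpha_0^o|^2=-|t^Tu|^2$ in the case of a lead. This gives $\|R\|\le1$, which closes the induction. It also gives the unitarity in (3) and the identity in (4). Finally, in the Dirichlet case the conjugate solution has $\alpha_x=(\bar R\bar u,0)$. So a real functional satisfies $\bar Rt=\bar t$.
\end{proof}

From now on $t\ne0$, the cone condition holds, and indices $a,b,c,d$ run over open channels. We measure length by $r=\la^2x$. Set
$$
s_a=1/v_a,\qquad s=\diag(s_a),\qquad S=W^{-1}\tr s,\qquad \delta=\|s\|/W .
$$
Then $s\ge1/2$ and $\|s\|^{7/4}\le W$. Summing the products of sines gives
\begin{equation}\label{sigma}
\sigma_{ab}:=s_as_b\sum_y\chi_a(y)^2\chi_b(y)^2=\frac{s_as_b}W\Bigl(1+\tfrac12\mathbf 1_{a=b}+\tfrac12\mathbf 1_{a+b=W}\Bigr).
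\end{equation}
We call the last two terms the \emph{sparse part} of $\sigma$. The matrix $\sS=\diag(\sum_b\sigma_{ab})$ has entries $s_a(S+O(\delta))$.

Let $A$ be a Hermitian Brownian motion, and let $B$ be an independent complex symmetric one. Their covariations per unit length are
$$
dA_{ab}\,dA_{ba}=dA_{aa}\,dA_{bb}=\sigma_{ab},\qquad dB_{ab}\,d\bar B_{ab}=\sigma_{ab}.
$$
All covariations not implied by these and by the symmetries vanish. In particular $dB_{ab}\,dB_{cd}=0$. Let $\cL$ be the generator of
\begin{equation}\label{sde}
\begin{aligned}
dt&=i(dA+R\,d\bar B)\,t-\sS t\,dr,\\
dR&=i(dB+dA\,R+R\,d\bar A+R\,d\bar B\,R)-(\sS R+R\sS+\tilde\sigma\circ R)\,dr .
\end{aligned}
\end{equation}
Here $\tilde\sigma_{ab}=(2-\mathbf 1_{a=b})\sigma_{ab}$, and $\circ$ is the entrywise product. We use \eqref{sde} only to compute $\cL F$ and the variation rate $[F]=\cL|F|^2-2\re(\bar F\cL F)$.

\begin{theorem}\label{t:avg}
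Let $F(r,R,t)$ be real and invariant under $(R,t)\mapsto(DRD,Dt)$ for all diagonal unitary $D$. Suppose that, up to a stopping time, $|t|$ and the derivatives of $F$ of order at most three near the current state are $O(W^C)$. Then up to that time the chain \eqref{rec} satisfies
\begin{equation}\label{dynkin}
F(r,R_r,t_r)=F(0,R_0,t_0)+\int_0^r(\partial_r+\cL)F+\mathcal M_r+\eps(1+r).
\end{equation}
Here $\mathcal M$ is a martingale with increments $\eps$ and predictable variation $\int_0^r[F]+\eps(1+r)$.

If $F$ is homogeneous of degree zero in $t$, the bounds are needed only at $|t|=1$. For $F=|t|^2$ no bound is needed, and the expected error in \eqref{dynkin} is $\eps(1+r)\max_{r'\le r}\E|t_{r'}|^2$. All of this remains true when the chain is restarted at a stopping time.
\end{theorem}

\begin{proof}
The rotation by $\zeta$ in \eqref{rec} does not change $F$. Write $(R,t)$ for the rotated state and $\tV$ for $\tV_x^{oo}$. Expand $J_x$ and use Lemma \ref{l:exact}. The increments of $t$ and $R$ are $\mathsf Mt$ and $\mathsf M(1+R)$, where
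\begin{equation}\label{step}
\mathsf M=i\la(1+R)\tV-\la^2(1+R)\bigl(\tV(1+R)\tV+\tV_x^{oc}\tV_x^{co}\bigr),
\end{equation}
up to two kinds of errors. The first has size $\la\eps$ and conditional mean zero. The second has size $\la^2\eps+\la^2W^C(1-1/W)^x$. For $t$, both are measured relative to $|t|$.

So the conditional mean increment of $F$ is $\la^2(\partial_r+\mathcal A)F$, up to errors of total size $\eps(1+r)$. Here $\mathcal A$ is the second order operator given by \eqref{step}. The conditional variance is $\la^2(\mathcal AF^2-2F\mathcal AF)$, with errors of the same total size.

To see how $\mathcal AF$ transforms under $D$, apply \eqref{step} at $(DRD,Dt)$ and undo the rotation. The first order increments become
$$
i\la(\hat A+R\overline{\hat B})t,\qquad i\la(\hat B+\hat AR+R\overline{\hat A}+R\overline{\hat B}R),\qquad
\hat A=D^{-1}\tV D,\quad \hat B=D^{-1}\tV D^{-1}.
$$
Every term of $\mathcal AF$ thus contains at most four factors $D_a^{\pm1}$. Hence $\mathcal AF=\sum_{|j|_1\le4}\Phi_j$, where $\Phi_j$ transforms by the character $D^j$.

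Along the chain, $\Phi_j(x+1)=\zeta^j\Phi_j(x)+\eps$. Summing and using \eqref{good} gives $\la^2\sum_x\Phi_j(x)=\eps(1+r)$ for $j\neq0$. The same argument applies to the conditional variance.

It remains to identify $\Phi_0$, which is the average over $D$. The averaged covariances of $\hat A,\hat B$ are those of $A,B$. The term $\tV(1+R)\tV$ averages to the drifts in \eqref{sde}. In the equation for $R$, the part $\tilde\sigma\circ R$ is the average of $\hat AR\overline{\hat A}$. Finally, $v$ is imaginary in closed channels, so $\tV_x^{oc}\tV_x^{co}$ is $i$ times a real symmetric matrix. Its average generates a rotation by some $D$, which annihilates $F$. Thus $\Phi_0=\cL F$. The assertions for homogeneous $F$ follow by rescaling $t$ at each step.
\end{proof}

\section{Local Limits of the Channel Profile}\label{s:local}

We label a channel by its speed, and view $s=1/v$ as a function on $[0,2]$. A function $\phi$ on $[0,2]$ also denotes the matrix $\diag(\phi(v_a))$. For a measure $z$ we write $z(\phi)=\int\phi\,dz$.

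The measures $m_W=W^{-1}\sum_a\delta_{v_a}$ converge to a nonatomic measure $m$, the image of $dq/\pi$ under $v(q)$. The speed vanishes like a square root at the threshold. Comparing Riemann sums with integrals, and using \eqref{good} for the extreme term, we get
\begin{equation}\label{ui}
\sup_W m_W(s^{7/4})<\infty .
\end{equation}
In particular $S\to m(s)$, and we also write $S$ for this limit. Note that $\theta^2=m(s)/m(v)$.

Put $P=tt^*/|t|^2$ and define the measures
$$
\rho=\frac1W\sum_{a,b}|R_{ab}|^2\delta_{(v_a,v_b)},\qquad
w=\sum_aP_{aa}\delta_{v_a},\qquad
\Pi=\sum_{a,b}|P_{ab}|^2\delta_{(v_a,v_b)} .
$$
The marginals of $\rho$ are at most $m_W$, and those of $\Pi$ are at most $w$. We also set
$$
p(\phi)=m_W(s\phi)+\rho(\phi\otimes s),\qquad w_j=w(s^j).
$$
The quantity that measures the deviation from equivalent channels is
\begin{equation}\label{err}
\cE=(\tr Z)^2+|Z|^2+\sum_as_a^2P_{aa}^2,\qquad Z=\frac{t^*(s-\theta)t}{|t|^2}.
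\end{equation}

\begin{theorem}\label{t:local}
Let $T=T_W\to\infty$, and start the chain from any states for which
$$
\frac{w_{3/4}(0)^2}T\to0,\qquad \frac1T\int_0^T\E\,\frac{\tr(1-RR^*)}W\,dr\to0 .
$$
Then
$$
\frac1T\int_0^T\E\,\cE\,dr\to0,\qquad\qquad \frac1T\int_0^T\E\,w_1^2\,dr=O(1).
$$
\end{theorem}

The starting states are arbitrary, so the conclusion is uniform in them. The proof rests on three lemmas. We write $s\oplus s=s\otimes1+1\otimes s$.

\begin{lemma}\label{l:ito}
Let $\phi,\phi'$ be real diagonal matrices, and let $t_i,t_j$ be columns of $t$. Then
\begin{align}
\cL(t_i^*\phi t_j)&=p(\phi)\,t_i^*st_j-2S\,t_i^*s\phi t_j+O\bigl(\delta\|\phi\|\,|s^{1/2}t_i|\,|s^{1/2}t_j|\bigr),\label{ito1}\\
[t_i^*\phi t_j]&\le C\delta\bigl(|\phi t_i|^2|s^{1/2}t_j|^2+|s^{1/2}t_i|^2|\phi t_j|^2\bigr).\label{ito2}
\end{align}
If $\|\phi\|,\|\phi'\|\le1$, then $[\rho(\phi\otimes\phi')]\le C/W$ and
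\begin{equation}\label{ito3}
\cL\rho(\phi\otimes\phi')=p(\phi)p(\phi')-2S\rho\bigl((s\oplus s)\,\phi\otimes\phi'\bigr)+O(\delta).
\end{equation}
\end{lemma}

\begin{lemma}\label{l:tight}
Under the assumptions of Theorem \ref{t:local}, $\int_0^T\E\,w_{5/4}^2\,dr=O(T)$. Moreover, let $r_0$ be uniform on $[0,T]$. Then the paths $r\mapsto(\rho,w,\Pi)_{r_0+r}$ are tight. Every limit is almost surely a weak solution, on the whole line, of
\begin{equation}\label{limit}
\dot\rho=p\otimes p-2S(s\oplus s)\rho,\qquad \dot w=Lw,\qquad \dot\Pi=(L\otimes1+1\otimes L)\Pi,
\end{equation}
where $p=sm+\rho(\cdot\otimes s)$ and $Lz=z(s)p-2Ssz$. Both marginals of $\rho$ equal $m$, the measure $w$ has mass one, the marginals of $\Pi$ are at most $w$, and $w(s)$ is locally integrable in $r$.
\end{lemma}

\begin{lemma}\label{l:milne}
There is a nonatomic probability measure $w^*$ with $w^*(s)=\theta$ and the following property. Every solution as in Lemma \ref{l:tight} has $w=w^*$ and $\Pi=\Pi(1)\,w^*\otimes w^*$ at all times.
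\end{lemma}

\begin{proof}[Proof of Theorem \ref{t:local}]
The second claim follows from Lemma \ref{l:tight}, since $w_1\le Cw_{5/4}$. For the first, let $\cE_N$ be \eqref{err} with $s$ replaced by $s_N=\min(s,N)$. Since $0\le s-s_N\le N^{-1/4}s^{5/4}$,
$$
\cE\le2\cE_N+CN^{-1/2}w_{5/4}^2 .
$$
On the other hand,
$$
\cE_N\le w(s_N-\theta)^2+\Pi\bigl((s_N-\theta)^{\otimes2}\bigr)+N^2\max_aP_{aa}.
$$
The right side is bounded, and $s_N$ is continuous on $[0,2]$. By Lemmas \ref{l:tight} and \ref{l:milne}, at time $r_0$ we have $w\to w^*$ and $\Pi-\Pi(1)w^*\otimes w^*\to0$ weakly in probability. As $w^*$ has no atoms, $\max_aP_{aa}\to0$ in probability. Therefore
$$
\limsup\E\,\cE(r_0)\le4\bigl(w^*(s_N)-\theta\bigr)^2+CN^{-1/2}.
$$
Now let $N\to\infty$.
\end{proof}

Lemma \ref{l:tight} is proved in Section \ref{s:tight}. We prove the other two here.

\begin{proof}[Proof of Lemma \ref{l:milne}]
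Integrate the first equation of \eqref{limit} from $-\infty$. Since $s\ge1/2$, the initial condition disappears, and
\begin{equation}\label{mild}
\rho_r=\int_0^\infty e^{-2S(s\oplus s)h}\,p_{r-h}\otimes p_{r-h}\,dh .
\end{equation}
Define measures recursively by
$$
\rho^{(0)}=0,\qquad p^{(j)}=sm+\rho^{(j)}(\cdot\otimes s),\qquad \rho^{(j+1)}=\frac{p^{(j)}\otimes p^{(j)}}{2S(s\oplus s)} .
$$
They increase with $j$. By \eqref{mild} and induction, $\rho^{(j)}\le\rho_r$ for all $j$ and $r$. Their limits $\rho^*,p^*$ satisfy $\rho^*\le\rho_r$ and
\begin{equation}\label{fixed}
2S(s\oplus s)\rho^*=p^*\otimes p^* .
\end{equation}
Let $\eta=S-\rho^*(s\otimes1)\ge0$. Comparing total masses in \eqref{fixed} gives $4S(S-\eta)=(2S-\eta)^2$, so $\eta=0$. Hence $\rho^*$ has marginals $m$, and therefore $\rho_r=\rho^*$ for all $r$. In particular $p_r=p^*$, the measure $p^*$ is absolutely continuous with respect to $m$, and $p^*(1)=2S$.

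Now integrate \eqref{fixed} against $v\otimes v$. Since $(s\oplus s)(v\otimes v)=v\oplus v$, we get the sum rule
$$
p^*(v)^2=4S\,m(v).
$$
The probability measure $w^*=vp^*/p^*(v)$ satisfies $Lw^*=0$, and
$$
w^*(s)=\frac{2S}{\sqrt{4S\,m(v)}}=\theta .
$$

It remains to show that $w$ and $\Pi$ forget the past. The measure $z=w-w^*$ has mass zero, so $z(s)=z(s-\frac12)$ and
$$
\dot z=z(s-\tfrac12)\,p^*-2Ssz .
$$
Fix $r_1$, and let $\tilde z$ solve $\dot{\tilde z}=|z(s-\frac12)|\,p^*-2Ss\tilde z$ with $\tilde z_{r_1}=|z_{r_1}|$. By variation of constants, $|z_r|\le\tilde z_r$ for $r\ge r_1$. As $s-\frac12\ge0$,
$$
\frac d{dr}\tilde z(1)\le2S\,\tilde z(s-\tfrac12)-2S\,\tilde z(s)=-S\,\tilde z(1).
$$
Thus $|z_r|(1)\le2e^{-S(r-r_1)}$. Letting $r_1\to-\infty$ gives $z=0$.

The marginals of $\Pi$ solve the same equation as $w$, so they equal $\Pi(1)w^*$. Hence $\Pi-\Pi(1)w^*\otimes w^*$ has zero marginals. We may again replace $s$ by $s-\frac12$ in both gain terms, and the same comparison shows that this measure vanishes.
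\end{proof}

\begin{proof}[Proof of Lemma \ref{l:ito}]
Put $M=R^*\phi R$. By \eqref{sde}, the martingale part of $t_i^*\phi t_j$ is
$$
i\,t_i^*\bigl(\phi\,dA-dA\,\phi+\phi R\,d\bar B-dB\,R^*\phi\bigr)t_j ,
$$
and its drift is $t_i^*(-2\sS\phi+dA\,\phi\,dA+dB\,M\,d\bar B)t_j$. The covariations give
\begin{equation}\label{wick}
dA\,\phi\,dA=\diag\Bigl(\sum_b\sigma_{ab}\phi_b\Bigr),\qquad
(dB\,M\,d\bar B)_{ad}=\mathbf 1_{a=d}\sum_b\sigma_{ab}M_{bb}+\mathbf 1_{a\ne d}\,\sigma_{ad}M_{da}.
\end{equation}
Replacing $\sigma_{ab}$ by $s_as_b/W$ in the two sums yields $p(\phi)s$. What is left has the form $s^{1/2}Ys^{1/2}$. Here $Y$ is $W^{-1}s^{1/2}M^Ts^{1/2}$ plus a matrix with at most two entries in each row and column, each of size $O(\delta\|\phi\|)$. This proves \eqref{ito1}.

For \eqref{ito2}, note that $\phi\,dA-dA\,\phi$ has zero diagonal. Every term in the martingale part is then controlled by
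$$
\sum_{a,b}\sigma_{ab}|y_a|^2|y'_b|^2\le\frac2W|s^{1/2}y|^2|s^{1/2}y'|^2\le2\delta\,|y|^2|s^{1/2}y'|^2 .
$$

For \eqref{ito3}, the variation rate of $R_{ab}$ is
\begin{multline*}
\sigma_{ab}+\sum_c\sigma_{ac}|R_{cb}|^2+\sum_d|R_{ad}|^2\sigma_{db}+\sum_{c,d}|R_{ac}|^2\sigma_{cd}|R_{db}|^2\\
+\sum_{c\ne d}\sigma_{cd}R_{ac}\bar R_{ad}R_{db}\bar R_{cb}
+O\Bigl(\sigma_{ab}|R_{ab}|^2+\mathbf 1_{a=b}\sum_c\sigma_{ac}|R_{ca}|^2\Bigr).
\end{multline*}
Multiply by $\phi_a\phi'_b/W$ and sum over $a,b$. Without the sparse part of $\sigma$, the first line gives $p(\phi)p(\phi')$. The drift $-\sS R-R\sS$ gives the second term of \eqref{ito3}, up to $O(\delta)$. Each remaining term, including the one from $\tilde\sigma\circ R$, is at most a constant times
$$
W^{-2}\sum_{c,d}s_cs_d|M_{cd}||M'_{cd}|\le W^{-2}\tr s^2\le C\delta
$$
for some contractions $M,M'$.

Finally, the martingale part of $\rho(\phi\otimes\phi')$ consists of a bounded number of terms $W^{-1}\tr(M\,dA)$ and $W^{-1}\tr(M\,dB)$, and their conjugates, with $\|M\|\le1$. Each has variation rate at most $CW^{-2}\sum_{a,b}\sigma_{ab}\le C/W$.
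\end{proof}

\section{Proof of Theorems \ref{t:lyap}--\ref{t:shape}}\label{s:proofs}

In the Dirichlet case with real functionals, Lemma \ref{l:exact} lets us write $R=QQ^T$ with $Q$ unitary, and then $t=Qy$ with $y$ real. So the Gram matrix $\Gamma=t^*t$ is real. For a real symmetric matrix $Y$, set $\|Y\|_*=\inf_{c\in\R}(|c|+|Y-cI|)$.

\begin{lemma}\label{l:gram}
In this case $\cL\Gamma=0$, and the variation rates of the entries of $\Gamma$ add up to at most $C|t|^4w_1^2/W$. For real symmetric $Y$, the following covariations hold up to an error $O\bigl(W^{-1}\|Y\|_*^2\,|t|^4(\cE+\cE^{1/2})\bigr)$:
$$
(\tr Y\,d\Gamma)^2\approx\frac{4\theta^2}W\tr(Y\Gamma Y\Gamma),\qquad
\tr(Y\,d\Gamma\,Y\,d\Gamma)\approx\frac{2\theta^2}W\bigl((\tr Y\Gamma)^2+\tr(Y\Gamma Y\Gamma)\bigr).
$$
\end{lemma}

\begin{proof}
Take $\phi=1$ in the proof of Lemma \ref{l:ito}. The drift vanishes by \eqref{wick}, because $M=1$. Since $t^*R=t^T$, we have $d\Gamma=-2\im(t^T d\bar B\,t)$. The bound on the variation follows from $\sigma_{ab}\le2s_as_b/W$. With $\Sigma=t^*st$,
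$$
d\Gamma_{ij}\,d\Gamma_{kl}=\frac2W\re\bigl(\Sigma_{ki}\Sigma_{lj}+\Sigma_{li}\Sigma_{kj}\bigr)
$$
up to terms from pairs of channels $b\in\{a,W-a\}$. These pairs contribute at most $CW^{-1}\|Y\|^2|t|^4\sum s_a^2P_{aa}^2$ to either expression. The main terms are
$$
\frac4W\re\tr(Y\Sigma Y\Sigma^T)\qquad\text{and}\qquad \frac2W\re\bigl((\tr Y\Sigma)^2+\tr(Y\Sigma Y\Sigma)\bigr).
$$
Substitute $\Sigma=\theta\Gamma+|t|^2Z$, and use $|\tr YZ|\le\|Y\|_*(|\tr Z|+|Z|)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:lyap}]
Take the Dirichlet condition and $k$ real functionals whose whole span satisfies the cone condition. Such $k$-tuples contain a nonempty open set, because any functional of $\psi_1^o$ alone has $\bt_0^c=0$.

By a real change of basis, assume $\Gamma=I$ at $r=0$. Let $T=bW$ for a small constant $b$. Let $\varsigma$ be the first time at which $|\Gamma-I|\ge1/2$, or $T$ if that is smaller. Theorem \ref{t:local} applies, since $R$ is unitary and $w_{3/4}^2\le\|s\|^{3/2}=o(W)$. Together with Theorem \ref{t:avg} and Lemma \ref{l:gram}, it gives $\E|\Gamma_\varsigma-I|^2\le Cb$. We fix $b$ so that $\E\varsigma\ge T/2$.

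Before $\varsigma$, Lemma \ref{l:gram} with $Y=\Gamma^{-1}$ gives
$$
\cL\log\det\Gamma=-\tfrac12\tr(Y\,d\Gamma\,Y\,d\Gamma)=-\frac{\theta^2k(k+1)}W+\frac{O(\cE+\cE^{1/2})}W .
$$
By Theorems \ref{t:avg} and \ref{t:local},
$$
\E\Bigl(\log\det\Gamma_\varsigma+\frac{\theta^2k(k+1)}W\,\varsigma\Bigr)=o(1),
$$
uniformly in the starting state. At time $\varsigma$ we orthonormalize again and repeat. The increments over these blocks are bounded. So the strong law for martingales shows that, almost surely, every limit point of $x^{-1}\log\det\Gamma_x$ as $x\to\infty$ equals
\begin{equation}\label{rate}
-\bigl(k(k+1)+o(1)\bigr)/\xi,
\end{equation}
with a deterministic bound on the $o(1)$.

Now fix $W$ and $\la$. By Oseledets' theorem, the $(W-1)$-dimensional space of Dirichlet solutions has growth exponents $\mu_1\le\dots\le\mu_{W-1}$. They are taken, with multiplicity, from the numbers $\pm\gamma_j$. By Lemma \ref{l:exact}, $|\alpha_x|$ is comparable to $|(\psi_x,\psi_{x+1})|$, and $|t_x|$ is comparable to $|\bt_x|$ on the span of our functionals.

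Hence $(\det\Gamma_x)^{1/2}$ is comparable to a ratio of two volumes in this norm: that of a fixed basis of the common kernel of the functionals, over that of a fixed basis of all solutions. For almost every choice of functionals, the kernel has exponents $\mu_{k+1},\dots,\mu_{W-1}$. So $x^{-1}\log\det\Gamma_x\to-2(\mu_1+\dots+\mu_k)$, and by Fubini we may use \eqref{rate}.

The case $k=1$ shows that $\mu_1>0$, so that $\mu_j=\gamma_j$ for all $j$. Therefore $\xi(\gamma_1+\dots+\gamma_k)\to k(k+1)/2$ for every $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ohm}]
Use the lead condition and the functionals of Lemma \ref{l:exact}(4). Put $\Theta=tt^*=1-RR^*$, $g=\tr\Theta$ and $T=\la^2n$, so that $1\ll T\ll W$. We have $R^*R=1-\Theta^T$, so \eqref{wick} gives
\begin{equation}\label{Lg}
\cL g=-g^2\Bigl(\sum_{a,b}\sigma_{ab}P_{aa}P_{bb}+\sum_{a\ne b}\sigma_{ab}|P_{ab}|^2\Bigr)\le-\frac{g^2}{4W}.
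\end{equation}
Since $g\le W$, it follows that $\int_0^T\E(g/W)^2\,dr\le C$. Also $w_{3/4}(0)\le C$ by \eqref{ui}. So Theorem \ref{t:local} applies.

The first sum in \eqref{Lg} is $W^{-1}(\theta^2+O(\cE+\cE^{1/2}))$. The second is at most
$$
\frac{2|t^*st|^2}{Wg^2}\le\frac4W\bigl(\theta^2\tr P^2+\cE\bigr),
$$
and $\tr P^2\le1/g$ because $\Theta\le1$. The martingale part of $g$ is $-2\im\tr(\Theta R\,d\bar B)$. From $\Theta R=R\bar\Theta$ we get $\Theta R=\Theta^{1/2}R\bar\Theta^{1/2}$, and so
$$
[g]\le CW^{-1}|s^{1/2}\Theta Rs^{1/2}|^2\le CW^{-1}g^2w_1^2 .
$$
Consequently
$$
\cL\frac1g=\frac1W\Bigl(\theta^2+O\Bigl(\cE+\cE^{1/2}+\frac{1+w_1^2}g\Bigr)\Bigr),\qquad
\Bigl[\frac1g\Bigr]\le\frac{Cw_1^2}{Wg^2}.
$$
Stop when $1/g$ reaches $2\theta^2T/W$, which is $o(1)$. Initially $1/g=O(1/W)$. By Theorem \ref{t:local}, the accumulated drift error up to time $T$ has expectation $o(T/W)$, and the martingale has variance $O((T/W)^3)$. So $1/g=\theta^2r/W+o(T/W)$ in probability, uniformly up to the stopping time and $T$. With probability tending to one the process is not stopped before $T$. Since $\theta^2T/W=n/\xi$, the claim follows.
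\end{proof}

For Theorem \ref{t:shape} we first integrate out the boundary condition. Write $R_n=QQ^T$ in the Dirichlet case, and let $z$ be an independent standard real Gaussian vector. Let $\psi$ be the solution with $\alpha_n=(\bar Qz,0)$. It is real, since $R_n\bar Qz=Qz$. The next lemma is a multichannel form of the co-area argument in \cite{RV}, and is proved in the Appendix.

\begin{lemma}\label{l:palm}
The limit \eqref{palm} exists and equals $\E[\|\psi\|^2F(\nu_\psi)]/\E\|\psi\|^2$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{t:shape}]
Let $I_x=W^{-1}\alpha_x^{o*}s\,\alpha_x^o$. Let $M(h)=\exp(2\mathcal B_h-2h)$ for a standard Brownian motion $\mathcal B$.

\emph{Step 1: from $\psi$ to $I$.} By Lemma \ref{l:exact}, the closed parts of $\alpha_x$ and $\beta_x$ have size $\eps|\alpha_x^o|$. Also $\beta_x^o=\bar\alpha_x^o$. On a block of between $W^{201}$ and $2W^{201}$ consecutive slices, $\alpha^o$ evolves by $\zeta^{-1}$ up to a relative error $\eps$. By \eqref{good}, the terms containing $\zeta_a^{\pm2}$ average out. So on each block
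$$
\sum_x|\psi_x|^2=(2+o(1))\,W\sum_xI_x ,
$$
with a deterministic $o(1)$. Blocks have length $o(n)$, so we may replace $|\psi_x|^2$ by $I_x$ in Lemma \ref{l:palm}.

\emph{Step 2: finite dimensional distributions.} Fix distinct $y_i\in(0,1)$ and numbers $c_i>0$. Put $x_i=\lceil ny_i\rceil$ and $h_i=(n-x_i)/\xi$. We claim that
\begin{equation}\label{laplace}
\E\exp\Bigl(-\sum c_iI_{x_i}\Bigr)=\E\exp\Bigl(-S\sum c_iM(h_i)\Bigr)+o(1).
\end{equation}
The variable $c_iI_{x_i}$ is the sum of the squares of the real functionals $\re(e^T\alpha^o_{x_i})$. Here $e$ runs over the open basis vectors multiplied by $(c_is_a/W)^{1/2}$ and by $i(c_is_a/W)^{1/2}$. Such a functional has $\bt=(e+\bR\bar e)/2$ at $x_i$, and together they satisfy the cone condition.

We append these columns to $\bt$ when the chain reaches $x_i$. This adds to $tt^*$ the matrix $c_i(s+RsR^*)/(2W)$, which has trace $c_iS$ and norm at most $c_i\delta$. At $x=n$ we have $t=Qy$ with $y$ real, and the functionals take the values $y^Tz$. Integrating over $z$ shows that the left side of \eqref{laplace} is $\E\det(1+2\Gamma_n)^{-1/2}$.

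Let $\Phi_c=\det(1+c\Gamma)^{-1/2}$ and $Y=c(1+c\Gamma)^{-1}$. Then $\|Y\|_*\le c+c^2|t|^2$, and
$$
\cL\Phi_c=\Phi_c\bigl(\tfrac18(\tr Y\,d\Gamma)^2+\tfrac14\tr(Y\,d\Gamma\,Y\,d\Gamma)\bigr),\qquad
c^2\partial_c^2\Phi_c=\Phi_c\bigl(\tfrac14(\tr Y\Gamma)^2+\tfrac12\tr(Y\Gamma Y\Gamma)\bigr).
$$
For $|t|^2$ bounded, Lemma \ref{l:gram} therefore gives
\begin{equation}\label{dual}
\cL\Phi_c=\frac{\theta^2}W\,2c^2\partial_c^2\Phi_c+\frac{O\bigl((1+c^4)(\cE+\cE^{1/2})\bigr)}W .
\end{equation}
The operator $2c^2\partial_c^2$ is the generator of $M$. With $h=(n-x)/\xi$, consider
$$
F=\E_{\mathcal B}\Bigl[\Phi_{2M(h)}\exp\Bigl(-S\sum_{i:\,x_i>x}c_iM(h_i)\Bigr)\Bigr].
$$
Before the first $x_i$ this equals the expectation on the right of \eqref{laplace}. At $x=n$ it equals $\det(1+2\Gamma_n)^{-1/2}$.

Stop the chain when $|t|^2$ exceeds a large constant $N$. Since $\cL|t|^2=0$, Theorem \ref{t:avg} shows that this happens with probability $O(1/N)$. Between the $x_i$, we have $dh/dr=-\theta^2/W$. So \eqref{dual} gives $(\partial_r+\cL)F=O_N(\cE+\cE^{1/2})/W$. These intervals have length of order $W$ in the variable $r$. By Theorem \ref{t:local}, they change $\E F$ by $o(1)$.

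At $x_i$, the new columns increase $\log\det(1+ctt^*)$ by $c\,c_iS+O_N(c^2\delta)$. For $c=2M(h_i)$, this compensates the factor $\exp(-Sc_iM(h_i))$ that leaves $F$. Letting $N\to\infty$ proves \eqref{laplace}.

\emph{Step 3: the tilt.} Take a single point with $c_1=1$. Theorem \ref{t:avg} for $F=|t|^2$ gives $\E I_x=\E|t_n|^2=S+o(1)$, uniformly in $x$. Nonnegative variables that converge in law together with their means are uniformly integrable. This applies to $I_{\lceil ny\rceil}$ with $y$ uniformly random.

Hence the integral of $I_{\lceil ny\rceil}$ against a continuous function of $y$ is approximated in $L^1$, uniformly in $W$, by an average over finitely many independent uniform points. With \eqref{laplace}, we conclude that
$$
I_{\lceil ny\rceil}\,dy\ \Rightarrow\ S\,M\bigl(\tau(1-y)/8\bigr)\,dy,
$$
and that the total masses are uniformly integrable.

By Lemma \ref{l:palm}, the limiting shape is that of the right side, with its law weighted by the total mass. Equivalently, we choose $U$ uniformly and weight by $M(h_0)$, where $h_0=\tau(1-U)/8$. This weight has mean one for each $U$. By the Cameron--Martin formula, it turns $\log M(h)$ into $2\mathcal B_h-2|h-h_0|+2h_0$. Additive constants do not affect the shape. Substituting $h-h_0=\tau(U-y)/8$ and using Brownian scaling gives the stated density.
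\end{proof}

\section{Tightness}\label{s:tight}

The speeds come arbitrarily close to zero, so the coefficients of \eqref{sde} are unbounded. The remedy is that slow channels are also emptied quickly.

\begin{proof}[Proof of Lemma \ref{l:tight}]
Let $X_j=\tr(t^*s^jt)$, so that $w_j=X_j/X_0$. Let
$$
\eta=2S-p(1)=W^{-1}\tr\bigl(s(1-RR^*)\bigr)\in[0,S].
$$
Young's inequality and \eqref{ui} give $p(s^{3/4})\le2m_W(s^{7/4})\le C$. Also $\delta\|s\|^{3/4}\le1$. We sum Lemma \ref{l:ito} over the columns, using Minkowski's inequality for the variations. This gives
\begin{align*}
\cL X_{3/4}&\le CX_1-2SX_{7/4},&[X_{3/4}]&\le C\delta X_1X_{3/2},\\
\cL X_0&=-(\eta+O(\delta))X_1,&[X_0]&\le C\delta X_0X_1 .
\end{align*}
By It\^o's formula,
$$
\cL w_{3/4}^2\le2w_{3/4}\bigl(Cw_1-2Sw_{7/4}+(S+C\delta)w_{3/4}w_1\bigr)+C\delta\bigl(w_1w_{3/2}+w_{3/4}^2w_1\bigr).
$$
The function $j\mapsto w_j$ is log-convex and $w_0=1$. Hence
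$$
w_{3/4}w_1\le w_{7/4},\qquad w_1w_{3/2}\le w_{3/4}w_{7/4},\qquad w_{5/4}^2\le w_{3/4}w_{7/4},
$$
and $w_j\le w_{7/4}^{4j/7}$ for $0\le j\le7/4$. For large $W$ we get
$$
\cL w_{3/4}^2\le w_{3/4}(Cw_1-Sw_{7/4})\le C-c\,w_{5/4}^2 .
$$
Theorem \ref{t:avg} now gives, for every $T'\ge1$,
\begin{equation}\label{apriori}
\int_0^{T'}\E\,w_{5/4}^2\,dr\le C\bigl(T'+w_{3/4}(0)^2\bigr).
\end{equation}

Next let $\phi,\phi'$ be continuous on $[0,2]$. Observe that
$$
w(\phi)=\frac{\sum_it_i^*\phi t_i}{X_0},\qquad
\Pi(\phi\otimes\phi')=\frac{\sum_{i,j}(t_i^*\phi t_j)\overline{(t_i^*\phi't_j)}}{X_0^2}.
$$
Apply Lemma \ref{l:ito}, the product rule and the Cauchy--Schwarz inequality. The drifts of $w(\phi)$ and $\Pi(\phi\otimes\phi')$ are given by \eqref{limit} up to $O((\eta+\delta)w_1)$, and their variation rates are $O(\delta w_1)$. Lemma \ref{l:ito} treats $\rho(\phi\otimes\phi')$ directly.

All three functions are invariant, so Theorem \ref{t:avg} applies to them. Their drifts are $O(w_1)$. By \eqref{apriori}, these are bounded in $L^2$ on bounded intervals around $r_0$. The martingales tend to zero. As the measures live on a compact space and have bounded mass, the shifted paths are tight and their limits are continuous. The event that $r_0$ is within a fixed distance of $0$ or $T$ has vanishing probability.

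By assumption, $W^{-1}\tr(1-RR^*)\to0$ in $L^1$ on bounded intervals around $r_0$. So the limiting $\rho$ has marginals $m$. By \eqref{ui} also $\eta\to0$, and so the error terms disappear.

Finally we pass to the limit in the terms containing $s$, by truncating $s$ at a level $N$. For $\rho$ and $p$ the truncation error is $O(N^{-3/4})$, by \eqref{ui}. For $w$ and $\Pi$ it is $O(N^{-1/4}w_{5/4})$, which is controlled by \eqref{apriori}. This proves \eqref{limit} and the local integrability of $w(s)$.
\end{proof}

\section{Appendix}

\begin{lemma}\label{l:energies}
The set $(-4,4)\setminus\cG_W$ has measure $O(W^{-1/10})$.
\end{lemma}

\begin{proof}
The first condition in \eqref{good} removes a set of measure $O(W^{-1/10})$. For the second, fix $j$ with $0<|j|_1\le4$, and consider
$$
\mathcal P(E)=\prod_{\text{signs}}\Bigl(\prod_{a:\,j_a\neq0}\zeta_a^{\pm j_a}-1\Bigr).
$$
It has at most $16$ factors and is invariant under each map $\zeta_a\mapsto\zeta_a^{-1}$. So it is a real polynomial in $E$, of degree at most $32$.

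Let $e$ be the largest $e_a$ with $j_a\ne0$. Take $E=e+2+y$ with $0<y\le cW^{-2}$. Then all the $\zeta_a$ involved are positive, and each factor has the form $\exp(f(y))-1$. The $e_a$ are separated by at least a constant times $W^{-2}$. Hence $|f'(y)|\ge(5y)^{-1/2}-CW\ge1$ if $c$ is small. So at some $y$ all factors have absolute value at least $c'W^{-2}$. This gives $\max_{[-8,8]}|\mathcal P|\ge c''W^{-32}$.

The Remez inequality implies that a real polynomial of degree at most $32$ is smaller than $\kappa$ times its maximum over $[-8,8]$ only on a subset of measure $O(\kappa^{1/32})$. If the channels involved are open, then $|\mathcal P|\le2^{15}|\zeta^j-1|$. So the condition for $j$ fails on a set of measure $O(W^{-168/32})$. There are $O(W^4)$ choices of $j$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:palm}]
Here $n$, $W$ and $\la$ are fixed. For solutions at energies $\mu$ near $E$, keep the amplitudes \eqref{amp} defined at $E$. The boundary condition \eqref{bc} then reads $\alpha_n^c=0$ and $\alpha_n^o=\sC\beta_n^o$.

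Dirichlet solutions with $\alpha_n=(u,0)$ satisfy $\beta_n^o=R(\mu)u$. The matrix $R(\mu)$ is unitary, symmetric and analytic near $E$, uniformly in the bounded potential. For two such solutions $\psi,\psi'$ at energies $\mu,\mu'$, summation by parts gives
$$
(\mu-\mu')\sum_{x=1}^n\psi_x'^{\,T}\psi_x=\psi_n'^{\,T}\psi_{n+1}-\psi_{n+1}'^{\,T}\psi_n=i\,u'^{\,T}\bigl(R(\mu)-R(\mu')\bigr)u .
$$
So for the real solution $\psi^z$ with $u=\bar Qz$, we have $u^TR'(E)u=-i\|\psi^z\|^2$.

The number $\mu$ is an eigenvalue of $H_n$ exactly when $Q^T\sC R(\mu)\bar Q$ has eigenvalue $1$. At $\mu=E$ this matrix is $Q^T\sC Q$, which is a COE matrix independent of the potential. Its eigenphases have a constant one-point density and a bounded two-point density. Its eigenvectors are uniform on the real sphere and independent of the eigenphases.

Only eigenphases within $O(\eta)$ of zero can produce an eigenvalue in $[E-\eta,E+\eta]$. The probability that such a phase has another one within $\eta^{1/2}$ is $o(\eta)$, so we may ignore this event. Otherwise first order perturbation theory applies. An eigenphase $\varphi$ with unit eigenvector $z$ produces the eigenvalue $E+\varphi/\|\psi^z\|^2+o(\eta)$, with eigenvector $\psi^z+o(1)$.

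The numerator in \eqref{palm} is therefore $\mathrm{const}\cdot\eta\,\E[\|\psi^z\|^2F(\nu_{\psi^z})]+o(\eta)$, with $z$ uniform on the sphere. The denominator is the case $F=1$. Replacing $z$ by a Gaussian vector multiplies both by the same constant.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBD} S. Bachmann, M. Butz and W. De Roeck, Disordered quantum wires: microscopic origins of the DMPK theory and Ohm's law, \emph{J. Stat. Phys.} 148 (2012).

\bibitem{BD} S. Bachmann and W. De Roeck, From the Anderson model on a strip to the DMPK equation and random matrix theory, \emph{J. Stat. Phys.} 139 (2010).

\bibitem{Be} C. W. J. Beenakker, Random-matrix theory of quantum transport, \emph{Rev. Mod. Phys.} 69 (1997).

\bibitem{Ch} S. Chandrasekhar, \emph{Radiative Transfer}, Oxford University Press, 1950.

\bibitem{Do} O. N. Dorokhov, Transmission coefficient and the localization length of an electron in $N$ bound disordered chains, \emph{JETP Lett.} 36 (1982).

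\bibitem{Dr} R. Drogin, Localization of one-dimensional random band matrices, arXiv:2508.05802.

\bibitem{DL} L. Dumaz and C. Labb\'e, Localization crossover for the continuous Anderson Hamiltonian in 1-d, \emph{Invent. Math.} 235 (2024).

\bibitem{GR} P. Ghosal and G. Remy, Quantum unique ergodicity and the critical crossover for 1-d Gaussian band matrices, arXiv:2611.15085.

\bibitem{Ho} E. Hopf, \emph{Mathematical Problems of Radiative Equilibrium}, Cambridge University Press, 1934.

\bibitem{KVV} E. Kritchevski, B. Valk\'o and B. Vir\'ag, The scaling limit of the critical one-dimensional random Schr\"odinger operator, \emph{Comm. Math. Phys.} 314 (2012).

\bibitem{MPK} P. A. Mello, P. Pereyra and N. Kumar, Macroscopic approach to multichannel disordered conductors, \emph{Ann. Phys.} 181 (1988).

\bibitem{MT} P. A. Mello and S. Tomsovic, Scattering approach to quantum electronic transport, \emph{Phys. Rev. B} 46 (1992).

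\bibitem{Mi} A. D. Mirlin, Statistics of energy levels and eigenfunctions in disordered systems, \emph{Phys. Rep.} 326 (2000).

\bibitem{RV} B. Rifkind and B. Vir\'ag, Eigenvectors of the 1-dimensional critical random Schr\"odinger operator, arXiv:1605.00118.

\bibitem{SS} C. Sadel and H. Schulz-Baldes, Random Lie group actions on compact manifolds: a perturbative analysis, \emph{Ann. Probab.} 38 (2010).

\bibitem{SV} C. Sadel and B. Vir\'ag, A central limit theorem for products of random matrices and GOE statistics for the Anderson model on long boxes, \emph{Comm. Math. Phys.} 343 (2016).

\bibitem{SB} H. Schulz-Baldes, Perturbation theory for Lyapunov exponents of an Anderson model on a strip, \emph{Geom. Funct. Anal.} 14 (2004).

\bibitem{Th} D. J. Thouless, Maximum metallic resistance in thin wires, \emph{Phys. Rev. Lett.} 39 (1977).

\bibitem{VV} B. Valk\'o and B. Vir\'ag, Random Schr\"odinger operators on long boxes, noise explosion and the GOE, \emph{Trans. Amer. Math. Soc.} 366 (2014).

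\bibitem{YY} H.-T. Yau and J. Yin, Delocalization of one-dimensional random band matrices, arXiv:2501.01718.

\bibitem{Yin} J. Yin, The localization scale of the block Anderson model in one dimension at arbitrary coupling and volume, arXiv:2611.09776.

\end{thebibliography}

\end{document}
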